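\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator*{\Prob}{\mathbf{Pr}}
\DeclareMathOperator*{\Ex}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\acc}{\mathrm{acc}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cube}{\{-1,1\}^n}
\newcommand{\ind}[1]{\mathbf{1}\!\left[#1\right]}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ExpSum}{\textnormal{\textsc{ExpSum}}}
\newcommand{\ThrProb}{\textnormal{\textsc{ThresholdProb}}}
\newcommand{\Knap}{\textnormal{\#\textsc{Knapsack}}}

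\allowdisplaybreaks

\title{\bf On Approximating the Acceptance Probability\\ of Polynomial Threshold Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A polynomial threshold function (PTF) accepts the points at which a given polynomial is positive.
Its acceptance probability is easy to estimate by sampling.
We study how to estimate it without randomness, and we prove the following.
\begin{enumerate}
\item
For every fixed $d$, the fraction of $\cube$ accepted by a degree-$d$ PTF with arbitrary integer coefficients can be approximated to within $\pm\eps$ deterministically, in time polynomial in the input length and $1/\eps$.
To our knowledge, this was previously known only for $d=1$.
The result extends to Markov chain inputs, to Gaussian inputs, and to Boolean combinations of a constant number of PTFs.
\item
There is a deterministic fully polynomial-time approximation scheme, with relative error, for the total variation distance between a product distribution and a Bayes net of bounded in-degree and arbitrary treewidth.
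There is also one for every fixed absolute moment of a constant-degree polynomial.
\end{enumerate}
\end{abstract}

\section{Introduction}
\label{sec:introduction}

Many quantities in computer science and statistics are probabilities of simply described events in a very large sample space.
Random sampling estimates such a probability to a small additive error.
A central aim of derandomization is to match this guarantee deterministically, without unproved assumptions.
Events described by a low-degree polynomial inequality are a standard test case.
They include the decision regions of polynomial-kernel classifiers, the tails of $U$-statistics, and the event that a random assignment to a weighted constraint satisfaction problem reaches a given value.

A polynomial $p$ of degree $d$ with integer coefficients defines the \emph{polynomial threshold function (PTF)} $x\mapsto\ind{p(x)>0}$, whose \emph{acceptance probability} is
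\[
\acc(p)=\Prob_{x\sim\cube}[p(x)>0].
\]
Two familiar obstacles determine what can be asked of an algorithm for $\acc(p)$.
First, relative approximation is $\mathsf{NP}$-hard for $d\ge2$, because deciding whether $\acc(p)>0$ includes \textsc{Max-Cut}.
Second, additive error $\eps$ in time polynomial in the input length and $\log(1/\eps)$ would solve the $\#\mathsf{P}$-hard problem \Knap\ exactly, already for $d=1$.
This leaves additive error $\eps$ in time polynomial in $1/\eps$, which $O(1/\eps^2)$ random samples achieve.
So we ask:
\begin{quote}
For fixed $d$, can a deterministic algorithm approximate the acceptance probability of a degree-$d$ PTF to within $\pm\eps$, in time polynomial in the input length and $1/\eps$?
\end{quote}
For $d=1$ the answer is yes, by the approximation schemes for \Knap~\cite{GKM10,SVV12}.
For every $d\ge2$ the question has, to our knowledge, remained open.
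The algorithms of De, Diakonikolas, and Servedio~\cite{DDS13,DS14} take polynomial time for constant $\eps$, but their bounds are at least exponential in $1/\eps$.
For $\eps=1/n$, the best bound we know of is $\exp\bigl(2^{O(\sqrt{\log n})}\bigr)$~\cite{ST18}, which is not even quasi-polynomial.

Our starting point is the work of Bhattacharyya, Gayen, Meel, Myrisiotis, Pavan, and Vinodchandran~\cite{BGM23} on the total variation (TV) distance between product distributions.
They split the target quantity by scale into polynomially many counting problems.
Following~\cite{GKM10}, they solve each one by reading the variables in order and shrinking every layer of the resulting branching program to polynomial width.
The shrinking step needs the nodes of a layer to be totally ordered, and partial sums supply this order when $d=1$.
No such order is available when $d\ge2$.
We show that the plan can be carried out in every constant degree if the order is replaced by an inner product.

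\subsection{Our Contributions}

We obtain three groups of results.
\begin{enumerate}
\item
{\bf We answer the question above affirmatively for every $d$ (Theorem~\ref{thm:main}).}
For a degree-$d$ polynomial with $b$-bit coefficients, the running time is $(n^db/\eps)^{O(2^d)}$.
We make no regularity assumption, and the coefficients may be exponentially large.
The input may be drawn from any Markov chain over a finite alphabet, and the event may be any Boolean combination of a constant number of PTFs.
We also treat Gaussian inputs (Theorem~\ref{thm:gaussian}), for which a fully polynomial bound was known for $d\le2$~\cite{DDS13}.
\item
{\bf We estimate exponential sums of constant degree, to an arbitrary modulus, in deterministic fully polynomial time (Theorem~\ref{thm:expsum}).}
This is the engine of the paper.
We view each node of the branching program as a unit vector, and we shrink a layer by a greedy rule that needs only inner products.
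The point is that each inner product is itself an exponential sum of degree one less, so the algorithm can compute it by calling itself.
\item
{\bf We give a deterministic fully polynomial-time approximation scheme (FPTAS), with relative error, for the TV distance between a Bayes net of bounded in-degree and a product distribution (Theorem~\ref{thm:tv}).}
The treewidth of the Bayes net is unrestricted.
The second distribution cannot be a general Bayes net as well, since the problem is then $\mathsf{NP}$-hard at in-degree two~\cite{BGM23}.
We also give an FPTAS for absolute moments of constant-degree polynomials (Theorem~\ref{thm:moments}).
\end{enumerate}
Our improvement is in the dependence on $\eps$.
When $\eps$ is a constant and $d$ is large, the algorithm of~\cite{DS14} has a smaller exponent of $n$.

\subsection{Organization}

Section~\ref{sec:preliminaries} defines the problems, and Section~\ref{sec:related} reviews earlier results and the ideas that we borrow.
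Section~\ref{sec:expsum} contains the algorithm for exponential sums.
Section~\ref{sec:schemes} derives the approximation schemes from it, and Section~\ref{sec:conclusion} lists open questions.
Appendix~\ref{sec:appendix} proves Lemma~\ref{lem:logs}, a rounding statement.

\section{Preliminaries}
\label{sec:preliminaries}

We write $[n]=\{1,\dots,n\}$ and $(y)_+=\max(0,y)$, and $x_S$ is the restriction of a string $x$ to the coordinates in $S$.
Input numbers are integers or fractions written in binary, and time means bit operations.
Error parameters lie in $(0,1)$.
The TV distance between distributions $P$ and $Q$ on a finite set is $\dtv(P,Q)=\sum_x(Q(x)-P(x))_+$.

A \emph{Markov source} $D$ over $[q]^n$ is given by a start symbol $x_0\in[q]$ and stochastic $q\times q$ matrices $K_1,\dots,K_n$.
It assigns to $x$ the probability $\prod_{t=1}^nK_t(x_{t-1},x_t)$.
We write $D_{t,s}$ for the source on coordinates $t+1,\dots,n$ with start symbol $s$ and matrices $K_{t+1},\dots,K_n$.
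For $t=n$ this is the point mass on the empty string.
Product distributions are Markov sources.
So are the small-space sources used in~\cite{GKM10,BGM23}, once each symbol records both the emitted bit and the current node.

\begin{definition}
A \emph{$d$-local function} on $[q]^n$ is a sum $p(x)=\sum_{i=1}^mT_i(x_{S_i})$, where each $S_i\subseteq[n]$ has at most $d$ elements and each \emph{term} $T_i$ is given as a table of integers.
\end{definition}

A degree-$d$ polynomial on $\cube$ or $\{0,1\}^n$ with integer coefficients is a $d$-local function with $q=2$ and one term per monomial.
A $0$-local function is a constant.

We consider two problems.
In \ExpSum, the input is a Markov source $D$, a $d$-local function $p$, and an integer $M\ge1$.
The quantity sought is
\[
\Ex_{X\sim D}\cos\bigl(2\pi p(X)/M\bigr).
\]
In \ThrProb, the input is a Markov source $D$, $d$-local functions $p_1,\dots,p_k$, and the truth table of some $g:\{0,1\}^k\to\{0,1\}$.
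The quantity sought is
\[
\Prob_{X\sim D}\bigl[g\bigl(\ind{p_1(X)>0},\dots,\ind{p_k(X)>0}\bigr)=1\bigr].
\]
Computing $\acc(p)$ is a special case with $k=1$.
We always denote the bit length of the input by $L\ge2$.
Thus $L$ bounds $n$, $q$, the number of terms, and the bit length of each table entry.

A \emph{Bayes net} $P$ over $[q]^n$ consists of a directed acyclic graph on $[n]$, with parent sets $\Pi_i$, and conditional probability tables $P_i$.
It defines $P(x)=\prod_iP_i(x_i\mid x_{\Pi_i})$.
Its \emph{in-degree} is $\max_i|\Pi_i|$.

\begin{definition}
An \emph{$\eps$-estimate} of a real number $f$ is a rational number within $\eps$ of $f$.
An \emph{FPTAS} for a nonnegative quantity $f$ is a deterministic algorithm that outputs a number in $[f/(1+\eps),(1+\eps)f]$ in time polynomial in $L$ and $1/\eps$.
\end{definition}

The next two lemmas are needed only for the applications in Sections~\ref{sec:tv} and~\ref{sec:moments}.

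\begin{lemma}[Proof in Appendix~\ref{sec:appendix}]
\label{lem:logs}
Let $r_1,\dots,r_n$ be tables of nonnegative rationals, each depending on at most $d$ coordinates of $x\in[q]^n$, and let $\theta>0$ be rational.
One can compute in deterministic polynomial time a $d$-local function $p$ such that, for all $x$, we have $p(x)>0$ if and only if $\prod_ir_i(x)<\theta$.
\end{lemma}

\begin{lemma}[Hypercontractivity; see {\cite[Theorems 9.21 and 9.22]{OD14}}]
\label{lem:hyper}
Let $p$ have degree at most $d$, and let $\|p\|_r=(\Ex|p(X)|^r)^{1/r}$ for $X$ uniform on $\cube$.
Then $\|p\|_2\le e^d\|p\|_1$, and $\|p\|_r\le(r-1)^{d/2}\|p\|_2$ for all $r\ge2$.
\end{lemma}

\section{Related Work}
\label{sec:related}

For linear thresholds, deterministic schemes with relative error are due to Gopalan, Klivans, and Meka~\cite{GKM10} and to \v{S}tefankovi\v{c}, Vempala, and Vigoda~\cite{SVV12}.
Faster ones appear in~\cite{GMW18,JPS26}.

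In higher degree, most work proceeds through pseudorandom generators, since a generator with seed length $s$ yields an estimate from $2^s$ evaluations.
Diakonikolas, Kane, and Nelson~\cite{DKN10} achieved seed length $\poly(1/\eps)\log n$ for $d=2$.
Meka and Zuckerman~\cite{MZ13} achieved $\eps^{-O(d)}\log n$ for all $d$.
For $d=2$, Kane and Rao~\cite{KR18} made the dependence on $1/\eps$ subpolynomial, though not logarithmic.
The generator of Servedio and Tan~\cite{ST18} for a threshold gate over constant-depth circuits gives seed length $2^{O(\sqrt{\log n})}+\mathrm{polylog}(1/\eps)$ for PTFs of fixed degree.

The closest results to ours use algorithms that inspect the polynomial.
For $d=2$, De, Diakonikolas, and Servedio~\cite{DDS13} obtained time $\poly(n)\,2^{\poly(1/\eps)}$ on the Boolean cube and fully polynomial time for Gaussian inputs.
They treated functions of a constant number of quadratic PTFs in~\cite{DDS14}.
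For general $d$, De and Servedio~\cite{DS14} obtained time $O_{d,\eps}(1)\cdot\poly(n^d)$, and a similar bound for absolute moments.
These algorithms rest on regularity lemmas and central limit theorems, and ours uses neither.

For TV distance, Feng, Guo, Jerrum, and Wang~\cite{FGJW23} gave a randomized scheme for two product distributions.
Feng, Liu, and Liu~\cite{FLL24} gave an FPTAS that also covers Markov chains.
Randomized schemes are known for Bayes nets of small treewidth and for a Bayes net against the uniform distribution~\cite{BGM24}, as well as for structured probabilistic circuits~\cite{BCFM26}.
Recent deterministic schemes cover mixtures with a constant number of components and latent-tree Ising models~\cite{Fu26}, and certain spin systems~\cite{LY26}.
For bounded in-degree, Theorem~\ref{thm:tv} derandomizes the result of~\cite{BGM24} about the uniform distribution and extends it to all product distributions.

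Several of our ingredients are known.
Lemma~\ref{lem:compress} is Maurey's approximation lemma~\cite{Pis81} in a greedy form, which goes back to Jones~\cite{Jon92} and is closely related to kernel herding~\cite{CWS10}.
Lacoste-Julien, Lindsten, and Bach~\cite{LLB15} used herding in place of the sampling step of a particle filter.
Lowering the degree by Cauchy--Schwarz and differencing is Weyl's method.
It also underlies Viola's generator for polynomials over finite fields~\cite{Vio09}, whose dependence on the error deteriorates with $2^d$ as ours does.
Gopalan, Kane, and Meka~\cite{GKM15} reduced halfspaces to exponential sums of degree one.
Writing a threshold as a disjoint union of equations is due to Hansen and Podolskii~\cite{HP10}.
In Section~\ref{sec:tv}, the geometric layers and their resummation come from~\cite{BGM23}, and the decomposition by first index comes from Karp and Luby~\cite{KL83}.
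The comparison with local distances there is in the spirit of~\cite{FGJW23,BGM24}.
What we add is the recursion of Section~\ref{sec:expsum}, in which differencing supplies the inner products that the greedy rule needs, together with its consequences.

\section{Estimating Exponential Sums}
\label{sec:expsum}

This section proves the result on which all our schemes rest.

\begin{theorem}
\label{thm:expsum}
A deterministic algorithm computes an $\eps$-estimate for \ExpSum\ in time $(L/\eps)^{O(2^d)}$.
\end{theorem}

\paragraph{Proof overview:}

We read the coordinates from left to right and keep a list of $N=\poly(nq/\eps)$ prefixes.
Extending each prefix by one symbol gives up to $qN$ weighted prefixes.
We must then return to $N$ prefixes while nearly preserving their average value, where the value of a prefix is the conditional expectation of the cosine.

We cannot compute these values, since each is an instance of the original problem.
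Instead we attach to a prefix $a$ the unit vector $y\mapsto e^{2\pi\mathrm{i}p(a,y)/M}$ in a space of functions of the suffix $y$.
The value of $a$ is a fixed linear functional of this vector, so it is enough to preserve the average vector.
A greedy rule does this, given approximate inner products.

The inner product of the vectors of $a$ and $a'$ is an exponential sum for $p(a,y)-p(a',y)$.
In this difference, every term that avoids the prefix cancels, and every other term loses a variable.
The difference is therefore $(d-1)$-local, and the recursion has depth $d$.

\paragraph{Detailed proof:}

We start with the greedy rule.

\begin{lemma}
\label{lem:compress}
Let $v_1,\dots,v_h$ be unit vectors in a real inner product space, let $w$ be a rational probability vector on $[h]$, and let $\mu=\sum_iw_iv_i$.
Suppose we are given $w$, an integer $N\ge1$, and rationals $G_{ij}$ with $|G_{ij}-\ip{v_i}{v_j}|\le1/N$ for all $i,j$.
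Then we can deterministically find $i_1,\dots,i_N\in[h]$, with repetitions allowed, such that
\[
\Bigl\|\frac1N\sum_{k=1}^Nv_{i_k}-\mu\Bigr\|\le\sqrt{8/N}.
\]
The time is polynomial in $N$ and the length of the given data.
\end{lemma}

\begin{proof}
Put $u_i=v_i-\mu$, so that $\|u_i\|\le2$.
Compute
\[
H_{ij}=G_{ij}-\sum_lw_lG_{il}-\sum_lw_lG_{lj}+\sum_{l,l'}w_lw_{l'}G_{ll'}.
\]
With exact inner products in place of $G$, this formula would give $\ip{u_i}{u_j}$.
Hence $|H_{ij}-\ip{u_i}{u_j}|\le4/N$.
Moreover $\sum_jw_jH_{ij}=0$ holds exactly for every $i$, whatever the errors in $G$.

Suppose $i_1,\dots,i_{k-1}$ have been chosen.
The $w$-average over $j$ of $\sum_{l<k}H_{i_lj}$ is zero, so we can choose $i_k$ with $\sum_{l<k}H_{i_li_k}\le0$.
After $N$ steps,
\[
\Bigl\|\sum_{k=1}^Nu_{i_k}\Bigr\|^2
=\sum_k\|u_{i_k}\|^2+2\sum_{l<k}\ip{u_{i_l}}{u_{i_k}}
\le4N+2\sum_{l<k}H_{i_li_k}+N(N-1)\frac4N
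\le8N.
\]
Dividing by $N^2$ gives the bound.
\end{proof}

Next we define the vectors.
Fix an instance $(D,p,M)$ with $d\ge1$.
For $0\le t\le n$ and a prefix $a\in[q]^t$, let
\[
F_t(a)=\Ex_{Y\sim D_{t,a_t}}\cos\bigl(2\pi p(a,Y)/M\bigr),
\]
where $a_0$ means the start symbol.
The number we want is $F_0$, the value of the empty prefix.
By the definition of a Markov source, for $a\in[q]^{t-1}$,
\begin{equation}
\label{eq:martingale}
F_{t-1}(a)=\sum_{s\in[q]}K_t(a_{t-1},s)\,F_t(a,s).
\end{equation}

For $t\in[n]$, let $\mathcal H_t$ consist of the tuples $f=(f_s)_{s\in[q]}$ in which $f_s$ is a complex-valued function on the support of $D_{t,s}$.
We regard $\mathcal H_t$ as a real vector space with the inner product
\[
\ip{f}{f'}=\sum_{s\in[q]}\ \Ex_{Y\sim D_{t,s}}\operatorname{Re}\bigl(f_s(Y)\overline{f'_s(Y)}\bigr).
\]
For $a\in[q]^t$, let $v_a\in\mathcal H_t$ have the function $y\mapsto e^{2\pi\mathrm{i}p(a,y)/M}$ as its component $s=a_t$, and zero as all other components.
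Then $\|v_a\|=1$.

\begin{claim}
\label{clm:functional}
For any two distributions $A$ and $B$ on $[q]^t$,
\[
\Bigl|\Ex_{a\sim A}F_t(a)-\Ex_{a\sim B}F_t(a)\Bigr|
\le\sqrt q\,\Bigl\|\Ex_{a\sim A}v_a-\Ex_{a\sim B}v_a\Bigr\|.
\]
\end{claim}

\begin{proof}
Let $\xi\in\mathcal H_t$ have the constant function $1$ in every component.
Then $\|\xi\|=\sqrt q$ and $F_t(a)=\ip{v_a}{\xi}$.
Apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{claim}
\label{clm:degree}
Let $a,a'\in[q]^t$.
If $a_t\ne a'_t$, then $\ip{v_a}{v_{a'}}=0$.
If $a_t=a'_t$, then $\ip{v_a}{v_{a'}}$ is the value of an \ExpSum\ instance $(D_{t,a_t},p',M)$ in which $p'$ is $(d-1)$-local.
The function $p'$ is computable in polynomial time, has no more table entries than $p$, and has all its entries in $\{0,\dots,M-1\}$.
\end{claim}

\begin{proof}
In the first case the two vectors lie in different components.
In the second case,
\[
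\ip{v_a}{v_{a'}}=\Ex_{Y\sim D_{t,a_t}}\cos\bigl(2\pi(p(a,Y)-p(a',Y))/M\bigr).
\]
A term $T_i$ with $S_i\cap[t]=\emptyset$ takes the same value at $(a,y)$ and at $(a',y)$.
Therefore
\[
p(a,y)-p(a',y)=\sum_{i:\,S_i\cap[t]\ne\emptyset}\Bigl(T_i\bigl((a,y)_{S_i}\bigr)-T_i\bigl((a',y)_{S_i}\bigr)\Bigr).
\]
The $i$-th summand is a single table on the coordinates $S_i\setminus[t]$, and there are at most $d-1$ of these.
Reducing the tables modulo $M$ leaves the cosine unchanged and gives $p'$.
\end{proof}

We can now give the algorithm.

\begin{proof}[Proof of Theorem~\ref{thm:expsum}]
Put $\kappa=32qn^2$, where $n$ is the number of coordinates of the original instance.
We keep $\kappa$ fixed throughout the recursion.
For an integer $E\ge1$, the following procedure $\mathrm{Est}_d(D,p,M,E)$ returns a $(1/E)$-estimate for a $d$-local instance with $n'\le n$ coordinates.
\begin{enumerate}
\item
If $d=0$ or $n'=0$, then $p$ is a constant.
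Return $\cos(2\pi p/M)$ to within $1/E$.
\item
Set $N=\kappa E^2$, and let $A_0$ be the point mass on the empty prefix.
\item
For $t=1,\dots,n'$ do the following.
\begin{enumerate}
\item
Compute the distribution $B_t$ of $(a,s)$, where $a\sim A_{t-1}$ and $s\sim K_t(a_{t-1},\cdot)$.
Its support has at most $qN$ elements.
\item
For all $a,a'$ in this support, compute a $(1/N)$-estimate of $\ip{v_a}{v_{a'}}$.
Use $0$ if $a_t\ne a'_t$.
Otherwise call $\mathrm{Est}_{d-1}(D_{t,a_t},p',M,N)$, with $p'$ from Claim~\ref{clm:degree}.
\item
Apply Lemma~\ref{lem:compress} to these estimates, with weights $B_t$.
Let $A_t$ be uniform on the resulting list of $N$ prefixes.
\end{enumerate}
\item
Return $\Ex_{a\sim A_{n'}}\cos(2\pi p(a)/M)$, an average of $N$ cosines, to within $1/(2E)$.
\end{enumerate}
The vectors $v_a$ occur only in the analysis and are never written down.
The algorithm calls the procedure with $E=E_0:=\lceil1/\eps\rceil$.

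\paragraph{Correctness:}

We use induction on $d$.
Step~1 is clearly correct.
Otherwise, the estimates in Step~3(b) are valid by Claim~\ref{clm:degree} and the induction hypothesis.
Lemma~\ref{lem:compress} and Claim~\ref{clm:functional} then give
\[
\Bigl|\Ex_{A_t}F_t-\Ex_{B_t}F_t\Bigr|\le\sqrt{\frac{8q}{N}}=\frac1{2nE}.
\]
By~\eqref{eq:martingale} we have $\Ex_{B_t}F_t=\Ex_{A_{t-1}}F_{t-1}$.
Summing over $t$ yields
\[
\Bigl|\Ex_{A_{n'}}F_{n'}-F_0\Bigr|\le\frac{n'}{2nE}\le\frac1{2E}.
\]
Since $F_{n'}(a)=\cos(2\pi p(a)/M)$, Step~4 returns a number within $1/E$ of $F_0$.

\paragraph{Running time:}

Let $E_j$ be the accuracy parameter at depth $j$ of the recursion, for $0\le j\le d$.
We have $E_{j+1}=\kappa E_j^2$, and so
\[
\kappa E_j=(\kappa E_0)^{2^j}.
\]
A call at depth $j<d$ makes at most $n(qE_{j+1})^2\le(\kappa E_{j+1})^2=(\kappa E_0)^{2^{j+2}}$ direct calls.
Multiplying these bounds, there are at most $(\kappa E_0)^{2^{d+2}}$ calls at each of the $d+1$ depths.

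It remains to check that the numbers stay short.
By Claim~\ref{clm:degree}, every instance in the recursion has length $\poly(L)$, independently of its depth.
The probabilities of $A_t$ are multiples of $1/N$, so those of $B_{t+1}$ have $O(L+\log N)$ bits.
A call with parameter $E$ can return its answer with $O(\log(2E))$ bits.
Thus each call takes time $\poly(L,E_d)$ apart from its recursive calls.
As $\kappa\le32L^3$, the total is $(L/\eps)^{O(2^d)}$.
\end{proof}

\section{Deterministic Approximation Schemes}
\label{sec:schemes}

We first pass from exponential sums to thresholds, which proves the main theorem.
We then apply that theorem to Gaussian inputs, to TV distance, and to absolute moments.

\subsection{Algorithm for \texorpdfstring{\ThrProb}{ThresholdProb}}
\label{sec:main}

\begin{theorem}
\label{thm:main}
A deterministic algorithm computes an $\eps$-estimate for \ThrProb\ in time $(L^k/\eps)^{O(2^d)}$.
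In particular, if $p$ is a polynomial of degree $d\ge1$ in $n\ge2$ variables with $b$-bit integer coefficients, then an $\eps$-estimate of $\acc(p)$ can be computed deterministically in time $(n^db/\eps)^{O(2^d)}$.
\end{theorem}

\paragraph{Proof overview:}

A local function may take exponentially many values, so we cannot enumerate the frequencies in the Fourier expansion of its sign.
Instead we split the event $p>0$ according to the coarsest binary scale at which the rounded-down terms already have a positive sum.
At that scale the rounded sum has only polynomially many possible values.
This turns the inequality into polynomially many disjoint systems of equations.
An equation can be tested modulo small primes, and a congruence modulo a small prime is a short average of cosines.
None of these steps increases the locality.

\paragraph{Detailed proof:}

We treat equations first.

\begin{lemma}
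\label{lem:equations}
Given a Markov source $D$ and $d$-local functions $r_1,\dots,r_s$, of total length $L$, one can deterministically compute a $\delta$-estimate of $\Prob_{X\sim D}[r_1(X)=\dots=r_s(X)=0]$ in time $(L/\delta)^{O(2^d)}$.
\end{lemma}

\begin{proof}
Let $W$ be $2$ plus the sum of the absolute values of all table entries, so that $|r_i(x)|<W$ for all $i$ and $x$.
The function $r=\sum_iW^{i-1}r_i$ is $d$-local.
It vanishes at $x$ if all the $r_i$ do.
Conversely, if $i$ is the least index with $r_i(x)\ne0$, then $r(x)\equiv W^{i-1}r_i(x)\not\equiv0\pmod{W^i}$.
So it suffices to estimate $\Prob[r(X)=0]$.

We have $|r(x)|<W^s\le2^B$ for $B=s\lceil\log_2W\rceil\le\poly(L)$.
Hence a nonzero value of $r$ has at most $B$ prime divisors.
Let $M_1,\dots,M_J$ be the first $J=\lceil2B/\delta\rceil$ primes, each of which is at most $\poly(J)$.
For every $x$,
\[
0\le\frac1J\sum_{j=1}^J\ind{M_j\text{ divides }r(x)}-\ind{r(x)=0}\le\frac\delta2.
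\]
For all integers $z$ and $M\ge1$, the indicator that $M$ divides $z$ equals $\frac1M\sum_{c=0}^{M-1}\cos(2\pi cz/M)$.
Therefore $\Prob[r(X)=0]$ is within $\delta/2$ of
\[
\frac1J\sum_{j=1}^J\frac1{M_j}\sum_{c=0}^{M_j-1}\Ex\cos\bigl(2\pi c\,r(X)/M_j\bigr).
\]
This is a convex combination of $\poly(L/\delta)$ values of $d$-local \ExpSum\ instances, each of length $\poly(L/\delta)$.
We estimate each of them to within $\delta/2$ by Theorem~\ref{thm:expsum}.
\end{proof}

Next comes the decomposition by scale, a version of the one in~\cite{HP10}.
Let $p(x)=\sum_{i=1}^mT_i(x_{S_i})$, with all table entries less than $2^b$ in absolute value.
For $0\le j\le b$, define the $d$-local function
\[
p^{(j)}(x)=\sum_{i=1}^m\bigl\lfloor T_i(x_{S_i})/2^j\bigr\rfloor.
\]

\begin{claim}
\label{clm:scales}
The set $\{x:p(x)>0\}$ is the disjoint union of the $bm^2$ sets
\[
\bigl\{x:p^{(j)}(x)=u\text{ and }p^{(j+1)}(x)=v\bigr\},
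\]
where $j,u,v$ are integers with $0\le j<b$, $\ 1\le u\le m$, and $-m<v\le0$.
\end{claim}

\begin{proof}
For an integer $z$, the difference $\lfloor z/2^j\rfloor-2\lfloor z/2^{j+1}\rfloor$ is $0$ or $1$.
Hence
\begin{equation}
\label{eq:carry}
2p^{(j+1)}(x)\le p^{(j)}(x)\le2p^{(j+1)}(x)+m.
\end{equation}
Fix $x$, and let $I$ be the set of indices $j$ with $p^{(j)}(x)\ge1$.
By the left inequality in~\eqref{eq:carry}, if $j+1\in I$ then $j\in I$.
Every term of $p^{(b)}$ is $0$ or $-1$, so $b\notin I$.
Also $0\in I$ if and only if $p(x)>0$.

If $p(x)\le0$, then $I$ is empty and $x$ lies in none of the sets.
If $p(x)>0$, then exactly one $j<b$, namely $\max I$, has $u:=p^{(j)}(x)\ge1$ and $v:=p^{(j+1)}(x)\le0$.
For this $j$, the right inequality in~\eqref{eq:carry} gives $1\le u\le2v+m$.
Thus $u\le m$ and $v>-m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The event of interest is a disjoint union of at most $2^k$ sign patterns.
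As $p_i$ is integer-valued, $p_i\le0$ is equivalent to $1-p_i>0$.
So each pattern is an intersection of $k$ events of the form $p>0$, where $p$ is $d$-local with $b,m=O(L)$.

Apply Claim~\ref{clm:scales} to each of these $k$ events, and distribute the intersection over the unions.
This writes the event of interest as a disjoint union of $U\le L^{O(k)}$ events.
Each of them is a system of $2k$ equations in $d$-local functions, of length $\poly(L)$.
We estimate each probability to within $\eps/U$ by Lemma~\ref{lem:equations} and add the results.
The error is at most $\eps$, and the time is $(L^k/\eps)^{O(2^d)}$.

For the second statement, take $k=1$ and the uniform source.
There are at most $(n+1)^d$ monomials, each with a table of at most $2^d$ entries.
Hence $L\le n^{O(d)}b$.
\end{proof}

\subsection{Algorithm for Gaussian Inputs}
\label{sec:gaussian}

Theorem~\ref{thm:main} allows an alphabet of polynomial size, so continuous coordinates can simply be discretized.

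\begin{theorem}
\label{thm:gaussian}
Fix $d$.
Given a degree-$d$ polynomial $p$ in $n$ variables with integer coefficients, not necessarily multilinear, one can deterministically compute an $\eps$-estimate of $\Prob_{Z\sim N(0,1)^n}[p(Z)>0]$ in time $\poly(n,L,1/\eps)$.
\end{theorem}

\begin{proof}
Let $h=\lceil8(d+1)n/\eps\rceil$, and let $\Phi$ be the standard normal distribution function.
At the points $j/h$ with $|j|\le h^2$, compute a nondecreasing sequence of rationals in $[0,1]$ that are within $1/h$ of $\Phi(j/h)$, the last of them equal to $1$.
These values define a distribution $\nu$ on the grid.
The normal density is less than $1$ and $\Phi(-h)\le1/h$, so the distribution function of $\nu$ is everywhere within $2/h$ of $\Phi$.
Hence $\nu$ and $N(0,1)$ differ by at most $4/h$ on every interval.

When all variables but one are fixed, the set on which $p>0$ is a union of at most $d+1$ disjoint intervals.
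Replacing the coordinates one at a time, we find that $\Prob[p>0]$ changes by at most $4(d+1)n/h\le\eps/2$ between $N(0,1)^n$ and $\nu^n$.
On the grid, $h^dp$ is a $d$-local function whose tables have at most $(2h^2+1)^d$ integer entries each.
Now apply Theorem~\ref{thm:main} with error $\eps/2$.
\end{proof}

\subsection{Algorithm for the TV Distance Between a Bayes Net and a Product Distribution}
\label{sec:tv}

\begin{theorem}
\label{thm:tv}
For every fixed $\Delta$, there is an FPTAS for $\dtv(P,Q)$, where $P$ is a Bayes net over $[q]^n$ of in-degree at most $\Delta$ and $Q=Q_1\otimes\dots\otimes Q_n$ is a product distribution.
Its running time is $(L/\eps)^{O(2^\Delta)}$.
\end{theorem}

\paragraph{Proof overview:}

As in~\cite{BGM23}, we approximate the distance by a positive combination of tail probabilities at geometrically spaced thresholds.
There the tails are \Knap\ instances, and here they are $(\Delta+1)$-local threshold events.
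Theorem~\ref{thm:main} gives only additive error, while the distance may be exponentially small.
So we cover each tail by local events and apply the theorem conditionally on each of them.
Summed over all thresholds, the weight of the covering events is at most $4n^2$ times the distance.

\paragraph{Detailed proof:}

All probabilities and expectations below are under $Q$.
Let $S_i=\Pi_i\cup\{i\}$.
Define $r_i(x)=P_i(x_i\mid x_{\Pi_i})/Q_i(x_i)$ if $Q_i(x_i)>0$, and $r_i(x)=1$ otherwise.
Put
\[
g_i=(1-r_i)_+
\qquad\text{and}\qquad
Y=\Bigl(1-\prod_{i=1}^nr_i\Bigr)_+.
\]
Both $r_i$ and $g_i$ depend only on $x_{S_i}$.
On the support of $Q$ we have $\prod_ir_i=P/Q$, so $\dtv(P,Q)=\Ex Y$.

\begin{claim}
\label{clm:local}
We have $Y\le\sum_ig_i$, and $\Ex g_i\le2\dtv(P,Q)$ for every $i$.
\end{claim}

\begin{proof}
Since $r_i\ge1-g_i$ and $g_i\in[0,1]$, we have $\prod_ir_i\ge\prod_i(1-g_i)\ge1-\sum_ig_i$.
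This is the first bound.

For the second, write $P_S$ and $Q_S$ for the marginals on a set $S$.
Define a distribution on $[q]^{S_i}$ by $R(z)=Q_{\Pi_i}(z_{\Pi_i})P_i(z_i\mid z_{\Pi_i})$.
Then
\[
\Ex g_i=\sum_z\bigl(Q_{S_i}(z)-R(z)\bigr)_+
=\dtv(Q_{S_i},R)
\le\dtv(Q_{S_i},P_{S_i})+\dtv(P_{S_i},R).
\]
The distributions $P_{S_i}$ and $R$ generate $z_i$ from $z_{\Pi_i}$ by the same table.
So the last term equals $\dtv(P_{\Pi_i},Q_{\Pi_i})$.
Taking marginals does not increase TV distance, so each of the two terms is at most $\dtv(P,Q)$.
\end{proof}

\begin{claim}
\label{clm:tail}
Given rationals $t,\delta\in(0,1)$, one can deterministically estimate $\Prob[Y>t]$ to within $\delta\sum_i\Prob[ng_i>t]$.
The time is $((L+\ell)/\delta)^{O(2^\Delta)}$, where $\ell$ is the bit length of $t$.
\end{claim}

\begin{proof}
By Claim~\ref{clm:local}, if $Y>t$ then $ng_i>t$ for some $i$.
Splitting by the least such $i$ and by the value $z$ of $X_{S_i}$ gives
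\[
\Prob[Y>t]=\sum_{i=1}^n\ \sum_{\substack{z:\ ng_i(z)>t\\ Q_{S_i}(z)>0}}
Q_{S_i}(z)\,\Prob\bigl[Y>t\text{ and }ng_j\le t\text{ for all }j<i\bigm|X_{S_i}=z\bigr].
\]
The sum has at most $L$ terms, one for each of some entries of the tables of $P$.
Conditioned on $X_{S_i}=z$, the distribution $Q$ is still a product distribution.
The event $Y>t$ says that $\prod_jr_j<1-t$.
By Lemma~\ref{lem:logs}, it has the form $p_1>0$ for a $(\Delta+1)$-local function $p_1$.
The other condition says that $p_2\le0$, where $p_2=\sum_{j<i}\ind{ng_j>t}$ is also $(\Delta+1)$-local.

Theorem~\ref{thm:main} with $k=2$ gives a $\delta$-estimate of each conditional probability.
The coefficients $Q_{S_i}(z)$ are computed exactly, and they add up to $\sum_i\Prob[ng_i>t]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tv}]
Each value of $Y$ is a fraction whose denominator is a product of $n$ denominators of entries of the $r_i$.
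So we can compute an integer $1\le B\le\poly(L)$ such that every nonzero value of $Y$ exceeds $2^{-B}$.
Cut each interval $[2^{-i},2^{-i+1}]$, for $i\in[B]$, into $\lceil4/\eps\rceil$ equal parts.
This gives $\poly(L/\eps)$ rational points
\[
2^{-B}=t_0<t_1<\dots<t_J=1,
\qquad t_{j+1}\le(1+\eps/4)\,t_j.
\]
Set $c_0=t_1$ and $c_j=t_{j+1}-t_j$ for $1\le j<J$, and define
\[
\psi(y)=\sum_{j=0}^{J-1}c_j\ind{y>t_j}.
\]
If $y\le t_0$ then $\psi(y)=0$.
Otherwise $\psi(y)=t_{j+1}$, where $j$ is the largest index below $J$ with $t_j<y$.
Hence $\psi(y)\le(1+\eps/4)y$ for all $y\ge0$, and $\psi(y)\ge y$ for $y\in\{0\}\cup(t_0,1]$.
It follows that
\begin{equation}
\label{eq:layers}
\dtv(P,Q)\le\sum_{j=0}^{J-1}c_j\Prob[Y>t_j]\le(1+\eps/4)\,\dtv(P,Q).
\end{equation}

We output the sum in~\eqref{eq:layers}, with each probability replaced by its estimate from Claim~\ref{clm:tail} for $\delta=\eps/(16n^2)$.
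By Claim~\ref{clm:local}, this changes the sum by at most
\[
\delta\sum_{i=1}^n\sum_{j=0}^{J-1}c_j\Prob[ng_i>t_j]
=\delta\sum_{i=1}^n\Ex\psi(ng_i)
\le2\delta n\sum_{i=1}^n\Ex g_i
\le4\delta n^2\dtv(P,Q)
=\frac\eps4\dtv(P,Q).
\]
So the output lies between $(1-\eps/4)\dtv(P,Q)$ and $(1+\eps/2)\dtv(P,Q)$, which is within the required range.
The running time is that of $J$ applications of Claim~\ref{clm:tail}.
\end{proof}

\subsection{Algorithm for Absolute Moments}
\label{sec:moments}

Even moments of a polynomial can be computed by expanding a power of it.
Odd absolute moments were an application in~\cite{DDS13,DS14}, and we now obtain a fully polynomial bound for them.

\begin{theorem}
\label{thm:moments}
Fix integers $d,s\ge1$.
There is an FPTAS for $\Ex_{X\sim\cube}|p(X)|^s$, where $p$ is a degree-$d$ polynomial with integer coefficients.
\end{theorem}

\begin{proof}
Let $Y=|p(X)|^s$.
We compute $\Ex Y^2$ exactly by expanding $p^{2s}$, and we output $0$ if it vanishes.
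Otherwise, choose a power of two $\sigma$ with $\sqrt{\Ex Y^2}\le\sigma\le2\sqrt{\Ex Y^2}$.
Lemma~\ref{lem:hyper} and the inequality $\|p\|_1\le\|p\|_s$ give
\[
\sigma\le2\|p\|_{2s}^s\le2C\Ex Y,
\qquad\text{where }C=\bigl((2s-1)^{d/2}e^d\bigr)^s.
\]
Take an integer $h\ge12C/\eps$ with $h=O(C/\eps)$, and let
\[
Y'=\frac\sigma h\sum_{j=1}^{h^2}\ind{Y\ge j\sigma/h}.
\]
This is $Y$ rounded down to a multiple of $\sigma/h$ and capped at $h\sigma$.
So $0\le Y-Y'\le\sigma/h+Y^2/(h\sigma)$, and hence $0\le\Ex Y-\Ex Y'\le2\sigma/h$.

Since $p$ is integer-valued, the event $Y\ge j\sigma/h$ says that $|p|\ge\lceil(j\sigma/h)^{1/s}\rceil$.
This is a Boolean combination of two degree-$d$ thresholds.
By Theorem~\ref{thm:main}, we estimate each of these $h^2$ probabilities to within $1/h^2$, which gives $\Ex Y'$ to within $\sigma/h$.
The total error is at most $3\sigma/h\le(\eps/2)\Ex Y$.
\end{proof}

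\section{Conclusion}
\label{sec:conclusion}

For polynomial threshold functions of any fixed degree, a deterministic algorithm matches the guarantee of random sampling up to a polynomial in the running time (Theorems~\ref{thm:main} and~\ref{thm:gaussian}).
The proof shrinks the layers of a branching program using inner products that are computed recursively in lower degree (Theorem~\ref{thm:expsum}).
Summing over thresholds then gives relative-error schemes for TV distance and for absolute moments (Theorems~\ref{thm:tv} and~\ref{thm:moments}).

We leave three questions.
\begin{enumerate}
\item
Each level of our recursion squares the required accuracy.
Can the exponent $O(2^d)$ be replaced by $\poly(d)$?
\item
Our algorithm chooses its prefixes after seeing the polynomial.
Is there an explicit pseudorandom generator for degree-$d$ PTFs with seed length $O_d(\log(n/\eps))$?
\item
Can $k$ thresholds of fixed degree be handled in time $f(k)\cdot\poly(L/\eps)$, for some function $f$?
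\end{enumerate}

\begin{thebibliography}{BGMMPV24}
\small

\bibitem[BCFM26]{BCFM26}
A.~Bhattacharyya, G.~Cormode, Y.~Fu, and K.~S. Meel.
Total variation distance estimation through domain reduction.
arXiv:2609.18707, 2026.

\bibitem[BGMMPV23]{BGM23}
A.~Bhattacharyya, S.~Gayen, K.~S. Meel, D.~Myrisiotis, A.~Pavan, and N.~V. Vinodchandran.
On approximating total variation distance.
In \emph{IJCAI}, 2023. arXiv:2206.07209.

\bibitem[BGMMPV24]{BGM24}
A.~Bhattacharyya, S.~Gayen, K.~S. Meel, D.~Myrisiotis, A.~Pavan, and N.~V. Vinodchandran.
Total variation distance meets probabilistic inference.
In \emph{ICML}, 2024.

\bibitem[CWS10]{CWS10}
Y.~Chen, M.~Welling, and A.~Smola.
Super-samples from kernel herding.
In \emph{UAI}, 2010.

\bibitem[DDS13]{DDS13}
A.~De, I.~Diakonikolas, and R.~A. Servedio.
Deterministic approximate counting for degree-2 polynomial threshold functions.
\emph{Electronic Colloquium on Computational Complexity}, 2013.

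\bibitem[DDS14]{DDS14}
A.~De, I.~Diakonikolas, and R.~A. Servedio.
Deterministic approximate counting for juntas of degree-2 polynomial threshold functions.
In \emph{CCC}, 2014.

\bibitem[DKN10]{DKN10}
I.~Diakonikolas, D.~M. Kane, and J.~Nelson.
Bounded independence fools degree-2 threshold functions.
In \emph{FOCS}, 2010.

\bibitem[DS14]{DS14}
A.~De and R.~A. Servedio.
Efficient deterministic approximate counting for low-degree polynomial threshold functions.
In \emph{STOC}, 2014.

\bibitem[FGJW23]{FGJW23}
W.~Feng, H.~Guo, M.~Jerrum, and J.~Wang.
A simple polynomial-time approximation algorithm for the total variation distance between two product distributions.
\emph{TheoretiCS}, 2, 2023.

\bibitem[FLL24]{FLL24}
W.~Feng, L.~Liu, and T.~Liu.
On deterministically approximating total variation distance.
In \emph{SODA}, 2024.

\bibitem[Fu26]{Fu26}
Y.~Fu.
On deterministically computing total variation distance via zonotope compression.
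arXiv:2609.24235, 2026.

\bibitem[GKM10]{GKM10}
P.~Gopalan, A.~Klivans, and R.~Meka.
Polynomial-time approximation schemes for knapsack and related counting problems using branching programs.
arXiv:1008.3187, 2010.

\bibitem[GKM15]{GKM15}
P.~Gopalan, D.~M. Kane, and R.~Meka.
Pseudorandomness via the discrete Fourier transform.
In \emph{FOCS}, 2015.

\bibitem[GMW18]{GMW18}
P.~Gawrychowski, L.~Markin, and O.~Weimann.
A faster FPTAS for \#Knapsack.
In \emph{ICALP}, 2018.

\bibitem[HP10]{HP10}
K.~A. Hansen and V.~V. Podolskii.
Exact threshold circuits.
In \emph{CCC}, 2010.

\bibitem[Jon92]{Jon92}
L.~K. Jones.
A simple lemma on greedy approximation in Hilbert space and convergence rates for projection pursuit regression and neural network training.
\emph{Annals of Statistics}, 20(1), 1992.

\bibitem[JPS26]{JPS26}
C.~Jin, J.~Park, and B.~Saha.
Faster deterministic approximation for counting knapsack.
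arXiv:2610.14595, 2026.

\bibitem[KL83]{KL83}
R.~M. Karp and M.~Luby.
Monte-Carlo algorithms for enumeration and reliability problems.
In \emph{FOCS}, 1983.

\bibitem[KR18]{KR18}
D.~M. Kane and S.~Rao.
A PRG for Boolean PTF of degree 2 with seed length subpolynomial in $\epsilon$ and logarithmic in $n$.
In \emph{CCC}, 2018.

\bibitem[LLB15]{LLB15}
S.~Lacoste-Julien, F.~Lindsten, and F.~Bach.
Sequential kernel herding: Frank--Wolfe optimization for particle filtering.
In \emph{AISTATS}, 2015.

\bibitem[LY26]{LY26}
Z.~Li and M.~Yang.
Deterministic approximation of the total variation distance between spin systems.
arXiv:2610.11812, 2026.

\bibitem[MZ13]{MZ13}
R.~Meka and D.~Zuckerman.
Pseudorandom generators for polynomial threshold functions.
\emph{SIAM Journal on Computing}, 42(3), 2013.

\bibitem[O'D14]{OD14}
R.~O'Donnell.
\emph{Analysis of Boolean Functions}.
Cambridge University Press, 2014.

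\bibitem[Pis81]{Pis81}
G.~Pisier.
Remarques sur un r\'esultat non publi\'e de B.~Maurey.
\emph{S\'eminaire d'Analyse Fonctionnelle}, \'Ecole Polytechnique, 1980--1981.

\bibitem[ST18]{ST18}
R.~A. Servedio and L.-Y. Tan.
Luby--Veli\v{c}kovi\'c--Wigderson revisited: Improved correlation bounds and pseudorandom generators for depth-two circuits.
In \emph{RANDOM}, 2018.

\bibitem[SVV12]{SVV12}
D.~\v{S}tefankovi\v{c}, S.~Vempala, and E.~Vigoda.
A deterministic polynomial-time approximation scheme for counting knapsack solutions.
\emph{SIAM Journal on Computing}, 41(2), 2012.

\bibitem[Vio09]{Vio09}
E.~Viola.
The sum of $d$ small-bias generators fools polynomials of degree $d$.
\emph{Computational Complexity}, 18(2), 2009.

\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:logs}}
\label{sec:appendix}

A product of short fractions that differs from $\theta$ cannot be extremely close to it.
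So logarithms computed to polynomially many bits decide the comparison exactly.

\begin{proof}[Proof of Lemma~\ref{lem:logs}]
Let $\beta\ge1$ be the least integer such that all numerators and denominators in the input are at most $2^\beta$.
Replace every zero table entry by $2^{-\beta(n+1)}$.
A product that contains a replaced entry is at most
\[
2^{-\beta(n+1)}\cdot2^{\beta(n-1)}=2^{-2\beta}<\theta.
\]
So the set of $x$ with $\prod_ir_i(x)<\theta$ is unchanged, and all entries are now positive.

Put $B=\beta(n+1)^2$ and
\[
\Lambda(x)=\ln\theta-\sum_{i=1}^n\ln r_i(x).
\]
The condition $\prod_ir_i(x)<\theta$ says that $\Lambda(x)>0$.
The number $e^{\Lambda(x)}$ is a ratio of two positive integers, each at most $2^B$.
Hence $\Lambda(x)>0$ implies $\Lambda(x)\ge\ln(1+2^{-B})\ge2^{-B-1}$.

Let $W=(2n+3)2^{B+1}$.
Compute an integer within $1$ of $W\ln\theta$ and, for every table entry $r$, an integer within $1$ of $-W\ln r$.
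This takes polynomial time, since $W$ has polynomially many bits.
These integers form a $d$-local function $\widetilde p$ with $|\widetilde p(x)-W\Lambda(x)|\le n+1$ for all $x$.
Set $p=\widetilde p-(n+1)$.
If $\Lambda(x)\le0$, then $p(x)\le0$.
If $\Lambda(x)>0$, then $p(x)\ge(2n+3)-2(n+1)=1$.
\end{proof}

\end{document}
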